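\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm,algpseudocode}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\kx}{\kappa_x}
\newcommand{\ky}{\kappa_y}
\newcommand{\kxy}{\kappa_{xy}}
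\newcommand{\one}{\mathbf{1}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}

\title{The Price of Nonlinear Coupling:\\ Tight Oracle Complexity of Heterogeneous Saddle Point Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For convex compositions and for bilinear saddle point problems, primal-dual sliding methods pay separately for each source of difficulty, and the costs add. We show that this fails for general smooth convex-concave couplings, and we determine the correct complexity up to universal constants. Let $\kx$, $\ky$ and $\kxy$ be the condition numbers of the primal block, the dual block and their interaction. Budgets of $a\log(1/\eps)$ primal and $b\log(1/\eps)$ dual partial gradients suffice if and only if, up to constants,
\[
a\ge \sqrt{\kx}+\kxy,\qquad b\ge\sqrt{\ky}+\kxy,\qquad ab\ge \kxy\sqrt{\kx\ky}.
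\]
The third condition is new, and its necessity holds for all randomized methods. Hence the gradient complexity of smooth strongly convex-strongly concave minimax optimization is $\Theta\big((\sqrt{\kx}+\sqrt{\ky}+\kxy+\kxy^{1/2}(\kx\ky)^{1/4})\log(1/\eps)\big)$. This closes the polynomial gap between the lower bound of Zhang, Hong and Zhang and the upper bound of Wang and Li. We obtain the same characterization without strong convexity. The main construction is a nonquadratic convex-concave function that has a bilinear coupling near its solution but switches that coupling off wherever a gradient would expose it.
\end{abstract}

\section{Introduction}

We study first-order methods for convex problems whose objective is a maximum over a dual variable,
\begin{equation}\label{eq:problem}
\min_{x\in\X}\max_{y\in\Y}\ \Lcal(x,y):=u(x)+\phi(x,y)-v(y).
\end{equation}
Here $u$ and $v$ are simple convex functions with domains $\X$ and $\Y$, and the coupling $\phi$ is smooth and convex-concave. Our interest is in \emph{heterogeneous} instances, where the curvature in $x$, the curvature in $y$ and the strength of the interaction lie on different scales. Three models are worth keeping in mind.
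\begin{itemize}
\item \emph{Compositions and Functional Constraints.} Minimizing $g_0(x)+h(g_1(x),\dots,g_m(x))+u(x)$, with $h$ convex and nondecreasing, is the case $\phi(x,y)=g_0(x)+\inner{y}{g(x)}$ and $v=h^*$. This is the model of Zoll and Grimmer~\cite{ZG}, who build on the method of Zhang and Lan~\cite{ZL} for constrained problems. The coupling is linear in $y$.
\item \emph{Bilinear Couplings.} Regularized regression and affinely constrained problems lead to $\phi(x,y)=f_1(x)+\inner{y}{Bx}-f_2(y)$. Both blocks may be curved, but they interact linearly.
\item \emph{Robust Optimization and Games.} When $y$ is an uncertain parameter or the strategy of an opponent, $\phi$ is usually nonlinear in both variables and comes with no decomposition.
\end{itemize}

We describe heterogeneity by three constants. For all $x,x'\in\X$ and $y,y'\in\Y$,
\begin{equation}\label{eq:constants}
\begin{aligned}
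\|\nabla_x\phi(x,y)-\nabla_x\phi(x',y')\|&\le L_x\|x-x'\|+M\|y-y'\|,\\
\|\nabla_y\phi(x,y)-\nabla_y\phi(x',y')\|&\le M\|x-x'\|+L_y\|y-y'\|.
\end{aligned}
\end{equation}
When $\phi$ is $\mu_x$-strongly convex in $x$ and $\mu_y$-strongly concave in $y$, set
\[
\kx:=\frac{L_x}{\mu_x},\qquad \ky:=\frac{L_y}{\mu_y},\qquad \kxy:=\frac{M}{\sqrt{\mu_x\mu_y}}.
\]

A recurring finding since Lan's gradient sliding~\cite{Lan} is that heterogeneous sources of difficulty can be paid for separately. This holds for sums~\cite{Lan,WOZL}, for compositions~\cite{ZL,ZG} and for minimization over two blocks~\cite{KGM}. For~\eqref{eq:problem}, the corresponding additive rate is
\begin{equation}\label{eq:additive}
\big(\sqrt{\kx}+\sqrt{\ky}+\kxy\big)\log(1/\eps).
\end{equation}
Zhang, Hong and Zhang~\cite{ZHZ} and Ibrahim et al.~\cite{IAGM} proved that this many gradients are necessary; see Ouyang and Xu~\cite{OX} for problems without strong convexity. For bilinear couplings the additive rate is attained~\cite{CLO,KGR,THO,JST}, and Nguyen and Gasnikov~\cite{NG} recently extended sliding in that setting to H\"older smooth blocks. Jin, Sidford and Tian~\cite{JST} also allow a nonlinear coupling term, but pay for its curvature at an unaccelerated rate.

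For general couplings, Lin, Jin and Jordan~\cite{LJJ} and Kovalev and Gasnikov~\cite{KG} settled the homogeneous case $L_x=L_y=M$. The best heterogeneous bound we know of is due to Wang and Li~\cite{WL}. After rescaling the variables so that $L_x=L_y$, it reads
\begin{equation}\label{eq:truth}
\big(\sqrt{\kx}+\sqrt{\ky}+\kxy+\kxy^{1/2}(\kx\ky)^{1/4}\big)\log(1/\eps),
\end{equation}
multiplied by logarithms of the condition numbers. They also showed that every \emph{quadratic} instance can be solved at the rate~\eqref{eq:additive}, up to a subpolynomial factor. To our knowledge, it has remained open whether the last term of~\eqref{eq:truth} can be removed in general.

\subsection{Our Contributions}

We prove that it cannot. More precisely, we count evaluations of $\nabla_x\phi$ and $\nabla_y\phi$ separately, as is customary for sliding methods, and identify all pairs of budgets that suffice. They are described by the region
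\begin{equation}\label{eq:region}
\Reg(\kx,\ky,\kxy):=\Big\{(a,b):\ a\ge\sqrt{\kx}+\kxy,\quad b\ge\sqrt{\ky}+\kxy,\quad ab\ge\kxy\sqrt{\kx\ky}\Big\}.
\end{equation}
The theory consists of three theorems, summarized in Table~\ref{tab:rates}.

\smallskip
\noindent-- Theorem~\ref{thm:upper} attains every point of $\Reg$ with a deterministic method. On the diagonal $a=b$ it gives~\eqref{eq:truth} with no extra logarithms.

\noindent-- Theorem~\ref{thm:lower}, our main result, shows that no randomized method succeeds outside a constant multiple of $\Reg$. So~\eqref{eq:truth} is the exact order of the complexity, and the hardest instances are polynomially harder than all quadratic ones.

\noindent-- Theorem~\ref{thm:cc} gives the same characterization for convex-concave problems on bounded domains.

\smallskip
Our method takes the problem constants as input, the lower bounds concern high dimensions, and we have not optimized universal constants. For H\"older smooth blocks we show that additivity can fail (Remark~\ref{rem:holder}), but we do not find the exact rate.

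\begin{table}[t]
\centering
\small
\renewcommand{\arraystretch}{1.9}
\begin{tabular}{lcc}
\toprule
Setting & Previously known lower bound & Additional term proved necessary here\\
\midrule
$\mu_x,\mu_y>0$ & $\big(\sqrt{\kx}+\sqrt{\ky}+\kxy\big)\log\dfrac1\eps$ & $\kxy^{1/2}(\kx\ky)^{1/4}\log\dfrac1\eps$\\
$\mu_x=\mu_y=0$ & $\sqrt{\dfrac{L_xD_x^2}{\eps}}+\sqrt{\dfrac{L_yD_y^2}{\eps}}+\dfrac{MD_xD_y}{\eps}$ & $\dfrac{M^{1/2}(L_xL_y)^{1/4}D_xD_y}{\eps}$\\
\bottomrule
\end{tabular}
\caption{Evaluations of $\nabla\phi$ needed for~\eqref{eq:problem}. In each row, the sum of the two entries is necessary and sufficient up to a universal constant. Here $D_x$ and $D_y$ are the diameters of $\X$ and $\Y$.}
\label{tab:rates}
\end{table}

\subsection{An Example of the Tradeoff}

Take $\kx=\ky=\kappa$ and $\kxy=\sqrt\kappa$, and ignore the factor $\log(1/\eps)$. Each source of difficulty costs $\kappa^{1/2}$ on its own, yet together they cost $\kappa^{3/4}$. The efficient budgets are $(\kappa^{1/2+s},\kappa^{1-s})$ for $0\le s\le1/2$. In particular, a method that queries the primal block at its accelerated rate must query the dual block at the unaccelerated rate.

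In general, the ratio between the product bound in~\eqref{eq:region} and the product of the two individual bounds is, within a factor of four,
\begin{equation}\label{eq:price}
\min\Big\{\sqrt{\kx},\ \sqrt{\ky},\ \kxy,\ \frac{\sqrt{\kx\ky}}{\kxy}\Big\}.
\end{equation}
So the two costs separate exactly when one block is well conditioned, or the interaction is weak, or the interaction dominates the curvature.

\paragraph{Outline.} Section~\ref{sec:prelim} fixes the model and reviews the tools we borrow. Section~\ref{sec:upper} gives the method and Section~\ref{sec:lower} the lower bound. Section~\ref{sec:cc} removes strong convexity and returns to compositions.

\section{Preliminaries}\label{sec:prelim}

Norms are Euclidean for vectors and spectral for matrices. We write $z=(x,y)$ and $\|z\|_\mu^2:=\mu_x\|x\|^2+\mu_y\|y\|^2$. The symbols $\bigO$, $\lesssim$ and $\gtrsim$ hide universal constants only.

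\paragraph{Assumed Structure of $\phi,u,v$.} The functions $u,v$ are closed, proper and convex, with closed domains $\X,\Y$. Their proximal operators and the projections onto $\X,\Y$ are available. The coupling $\phi$ is differentiable near $\X\times\Y$. On $\X\times\Y$ it is convex-concave and satisfies~\eqref{eq:constants}. In Sections~\ref{sec:upper} and~\ref{sec:lower} we assume $\mu_x,\mu_y>0$. There is then a unique saddle point $z^\star$, which is the zero of the monotone operator
\begin{equation}\label{eq:operator}
\A(z):=\big(\nabla_x\phi(z)+\partial u(x),\ -\nabla_y\phi(z)+\partial v(y)\big).
\end{equation}
Rescaling $x$ and $y$ by separate factors changes neither the condition numbers nor $\|\cdot\|_\mu$, so we may give $\mu_x$ and $\mu_y$ any positive values.

\paragraph{Oracles.} An \emph{$x$-call} at $z$ returns $\phi(z)$ and $\nabla_x\phi(z)$. A \emph{$y$-call} returns $\phi(z)$ and $\nabla_y\phi(z)$. A full gradient costs one call of each type. Our method queries only points of $\X\times\Y$, while our lower bounds allow queries anywhere.

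\paragraph{Hessians.} Let $\Scal(L_x,L_y,M)$ be the set of convex-concave functions that satisfy~\eqref{eq:constants} on the whole space, and let
\[
\Hcal(L_x,L_y,M):=\left\{\begin{pmatrix}H_1&B\\B^\top&-H_2\end{pmatrix}:\ 0\preceq H_1\preceq L_xI,\ \ 0\preceq H_2\preceq L_yI,\ \ \|B\|\le M\right\}.
\]
We say that a function \emph{has Hessians in} a compact convex set if its gradient is Lipschitz and its Hessian lies in that set almost everywhere. We use three standard facts.
\begin{enumerate}
\item[(H1)] A function is in $\Scal(L_x,L_y,M)$ if and only if it has Hessians in $\Hcal(L_x,L_y,M)$.
\item[(H2)] Having Hessians in a given compact convex set is preserved by mollification and by locally uniform limits.
\item[(H3)] If a $C^1$ function is $C^2$ with bounded Hessian outside the zero set of a nonzero polynomial, then its gradient is Lipschitz.
\end{enumerate}
The first two follow by mollifying. The third holds because a segment with an endpoint outside the zero set meets that set finitely often.

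\subsection{Key Techniques from Prior Works}

\noindent\emph{Inexact Proximal Steps.} We use the relative error criterion of Solodov and Svaiter~\cite{SS} and its accelerated form due to Monteiro and Svaiter~\cite{MS}. Wang and Li~\cite{WL} observed that after regularization of order $M$, the two blocks can be solved independently. Our outer loop is a form of the reformulation of Kovalev and Gasnikov~\cite{KG}, which turns a saddle problem into a minimization problem. At the innermost level we need the following result of Tseng~\cite{Tseng}. If $f$ is convex and $L$-smooth on $\X$, $x^\star$ minimizes $f+u$ and $x^0\in\X$, then an accelerated proximal gradient method uses $k$ gradients, all at points of $\X$, to find $x^k\in\X$ with
\begin{equation}\label{eq:tseng}
(f+u)(x^k)-(f+u)(x^\star)\le 2L\|x^0-x^\star\|^2/k^2 .
\end{equation}

\medskip
\noindent\emph{Accumulative Regularization.} Adding proximal terms of doubling strength converts progress in distance into a small residual. The idea is due to Allen-Zhu~\cite{AZ}. It was adapted to minimax problems by Chen and Luo~\cite{CL}, and Lan, Ouyang and Zhang~\cite{LOZ} used it to obtain rates without logarithmic loss. We apply it at two levels.

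\medskip
\noindent\emph{Chains and Random Rotations.} Classical lower bounds use functions that expose one coordinate per query~\cite{Nesterov,OX,ZHZ}. Random rotations extend such bounds to randomized methods~\cite{WS,CDHS}. Placing an inner chain in each link of an outer chain is familiar from nonconvex minimax problems~\cite{LTZJ,ZYGKH}. Our contribution is a way to do this while keeping convex-concavity and a small constant $M$.

\section{A Sliding Method for Nonlinear Couplings}\label{sec:upper}

Section~\ref{sec:anchor} builds a subroutine that produces small residuals, and Section~\ref{sec:method} places it inside an accelerated loop. The guarantees are stated in Section~\ref{sec:upper-guarantee} and proved in Section~\ref{sec:upper-analysis}.

\subsection{Inexact Steps and Small Residuals}\label{sec:anchor}

\begin{definition}
Let $\A$ be a $\nu$-strongly monotone operator with a zero, and let $e\in\A(z)$. The pair $(z,e)$ is a \emph{$\lambda$-step at $c$} if $\|e+\lambda(z-c)\|\le\frac\lambda2\|z-c\|$. It is a \emph{certificate from $z^0$} if $\|e\|\le\frac{\nu}{16}\|z-z^0\|$.
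\end{definition}

\begin{lemma}\label{lem:step}
Let $\A$ be $\nu$-strongly monotone with zero $z^\star$, and let $(z,e)$ be a $\lambda$-step at $c$. Then $\|z-c\|\le2\|c-z^\star\|$ and $\|e\|\le2\lambda\|c-z^\star\|$. Moreover, $c^+:=(\lambda c-e+\nu z)/(\lambda+\nu)$ satisfies
\[
\|c^+-z^\star\|^2\le\frac{\lambda}{\lambda+\nu}\|c-z^\star\|^2 .
\]
\end{lemma}
\begin{proof}
Put $\tilde c=c-e/\lambda$, so that $\|\tilde c-z\|\le\frac12\|c-z\|$. Expanding squares,
\begin{align*}
\|\tilde c-z^\star\|^2&=\|c-z^\star\|^2-\tfrac2\lambda\inner{e}{z-z^\star}+\|\tilde c-z\|^2-\|c-z\|^2\\
&\le\|c-z^\star\|^2-\tfrac{2\nu}\lambda\|z-z^\star\|^2-\tfrac34\|c-z\|^2 .
\end{align*}
Hence $\|z-c\|\le\frac2{\sqrt3}\|c-z^\star\|$ and $\|e\|\le\frac32\lambda\|z-c\|\le2\lambda\|c-z^\star\|$. The last claim follows from $c^+=(\lambda\tilde c+\nu z)/(\lambda+\nu)$ and convexity of the squared norm.
\end{proof}

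\begin{algorithm}[t]
\caption{Certificate by Accumulative Regularization}\label{alg:anchor}
\textbf{Input} a $\nu$-strongly monotone operator $\A$, a point $z^0$, and $\lambda>0$\\
\textbf{Initialize} $S$ as the least nonnegative integer with $2^S\nu\ge\lambda$
\begin{algorithmic}[1]
\For{$s=0,1,\dots,S$}
\State Let $\A_s:=\A+\sum_{i=1}^s2^{i-1}\nu(\,\cdot-z^i)$, with zero $z_s^\star$
\State Starting from $z^s$, find $z^{s+1}$ with $\|z^{s+1}-z_s^\star\|\le\frac1{100}\|z^s-z_s^\star\|$
\EndFor
\State Compute a $\lambda$-step $(z,e')$ for $\A_S$ at $z^{S+1}$
\State \Return $z$ and $e:=e'-\sum_{i=1}^S2^{i-1}\nu(z-z^i)$
\end{algorithmic}
\end{algorithm}

The operator $\A_s$ in Algorithm~\ref{alg:anchor} is $2^s\nu$-strongly monotone. In our applications it arises by adding quadratics to $u$ and $v$, which leaves them simple.

\begin{lemma}\label{lem:anchor}
Algorithm~\ref{alg:anchor} returns a certificate from $z^0$.
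\end{lemma}
\begin{proof}
Let $\gamma=1/100$ and $D=\|z^0-z_0^\star\|$. For $s\ge1$ we have $2^{s-1}\nu(z^s-z_s^\star)\in\A_{s-1}(z_s^\star)$. Monotonicity gives $\inner{z^s-z_s^\star}{z_s^\star-z_{s-1}^\star}\ge0$, and so $\|z^s-z_s^\star\|\le\|z^s-z_{s-1}^\star\|$. By induction, $\|z^s-z_s^\star\|\le\gamma^sD$ and $\|z^{s+1}-z^s\|\le2\gamma^sD$.

Lemma~\ref{lem:step} gives $\|z-z^{S+1}\|\le2\gamma^{S+1}D$ and $\|e'\|\le\nu(2\gamma)^{S+1}D$. Thus $\|z-z^i\|\le4\gamma^iD$ for each $i$, and $e\in\A(z)$ satisfies
\[
\|e\|\le2\nu D\sum_{i\ge1}(2\gamma)^i\le\nu D/20 .
\]
Strong monotonicity now gives $\|z-z_0^\star\|\le D/20$. Hence $\|z-z^0\|\ge19D/20$ and $\|e\|\le\frac{\nu}{19}\|z-z^0\|$.
\end{proof}

\begin{lemma}\label{lem:cost}
\begin{enumerate}
\item[(i)] Let $f$ be convex and $L$-smooth on $\X$, and let $f+u$ be $\nu$-strongly convex. A certificate for $\nabla f+\partial u$ from any point of $\X$ can be found with $\bigO(1+\sqrt{L/\nu})$ gradients.
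\item[(ii)] Suppose the operator~\eqref{eq:operator} is $\nu$-strongly monotone with $\nu\le M$. A certificate from any point can be found with $\bigO\big((M+\sqrt{L_xM})/\nu\big)$ $x$-calls and $\bigO\big((M+\sqrt{L_yM})/\nu\big)$ $y$-calls.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Run Algorithm~\ref{alg:anchor} with $\lambda=2L$. By~\eqref{eq:tseng} and strong convexity, stage $s$ costs $\bigO(1+\sqrt{L/(2^s\nu)})$ gradients, and these costs sum to the claimed bound. A proximal gradient step from $c$ to $x$ with stepsize $1/\lambda$ is a $\lambda$-step, with $e=\nabla f(x)-\nabla f(c)-\lambda(x-c)$.

(ii) We first compute a $\lambda$-step with $\lambda=4M$ at an arbitrary point $c$. Let $c'$ be the projection of $c$ onto $\X\times\Y$. Apply (i), with modulus $\lambda$ and starting points $c_x'$ and $c_y'$, to
\[
\min_x\ \phi(x,c_y')+u(x)+\tfrac\lambda2\|x-c_x\|^2
\qquad\text{and}\qquad
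\min_y\ -\phi(c_x',y)+v(y)+\tfrac\lambda2\|y-c_y\|^2 .
\]
This yields $z=(x,y)$ and a joint residual $\tilde e$ with $\|\tilde e\|\le\frac\lambda{16}\|z-c'\|$. The vector
\[
e:=\tilde e-\lambda(z-c)+\big(\nabla_x\phi(x,y)-\nabla_x\phi(x,c_y'),\ \nabla_y\phi(c_x',y)-\nabla_y\phi(x,y)\big)
\]
lies in $\A(z)$, and $\|e+\lambda(z-c)\|\le(\frac\lambda{16}+M)\|z-c'\|\le\frac\lambda2\|z-c\|$. So a $\lambda$-step costs $\bigO(1+\sqrt{L_x/M})$ $x$-calls and $\bigO(1+\sqrt{L_y/M})$ $y$-calls, and the same holds for every $\A_s$. By Lemma~\ref{lem:step}, stage $s$ of Algorithm~\ref{alg:anchor} needs $\bigO(1+M/(2^s\nu))$ such steps. The total is $\bigO(M/\nu)$ steps.
\end{proof}

\subsection{The Tradeoff Sliding Method}\label{sec:method}

Let $\bar\kappa:=\max\{1,\kxy\}$. The method has one free parameter $\theta\in[1,\bar\kappa]$, which shifts work between the two oracles. Algorithm~\ref{alg:tsm} covers $\theta\le\sqrt{\bar\kappa}$. For larger $\theta$, we exchange the two players, replace $\Lcal$ by $-\Lcal$, and run it with parameter $\bar\kappa/\theta$. The dual quadratic in line 3 has a positive sign on purpose. It uses up half of the strong concavity.

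\begin{algorithm}[t]
\caption{Tradeoff Sliding Method (TSM)}\label{alg:tsm}
\textbf{Input} $z^0\in\X\times\Y$ and $\theta\in[1,\sqrt{\bar\kappa}]$\\
\textbf{Initialize} $\sigma=\bar\kappa/\theta^2$, and rescale the variables so that $\mu_x=\sigma^{-2}$ and $\mu_y=1$.\\
\phantom{\textbf{Initialize}} Set $N=\lceil6\sigma\rceil$, $\omega_t=t/2$, $\Omega_t=t(t+1)/4$ and $p^0=w^0=z^0$.
\begin{algorithmic}[1]
\For{$t=1,\dots,N$}
\State $c^t\gets(\Omega_{t-1}p^{t-1}+\omega_tw^{t-1})/\Omega_t$
\State Find a certificate $(z^t,e^t)$ from $c^t$, with $\nu=\frac12$, for $\Lcal(x,y)+\frac12\|x-c_x^t\|^2+\frac14\|y-c_y^t\|^2$
\State $s^t\gets\big(e_x^t-(x^t-c_x^t),\ -e_y^t-\frac12(y^t-c_y^t)\big)$
\State $p^t\gets(x^t,\ y^t+s_y^t)$ and $w^t\gets w^{t-1}-\omega_ts^t$
\EndFor
\State \Return $z^+=(x^+,y^+):=\big(x^N,\ \sum_{t=1}^N\omega_ty^t/\Omega_N\big)$
\end{algorithmic}
\end{algorithm}

\subsection{Guarantees for TSM}\label{sec:upper-guarantee}

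\begin{proposition}\label{prop:tsm}
For every $(a,b)\in\Reg(\kx,\ky,\kxy)$, TSM with $\theta=\min\{\bar\kappa,a/\sqrt{\kx}\}$ makes $\bigO(a)$ $x$-calls and $\bigO(b)$ $y$-calls. For all $z=(x,y)\in\X\times\Y$, its output satisfies
\begin{equation}\label{eq:cycle}
\Lcal(x^+,y)-\Lcal(x,y^+)\le\tfrac1{18}\big(\|z-z^0\|_\mu^2+\|z^+-z^0\|_\mu^2\big).
\end{equation}
\end{proposition}

\begin{theorem}\label{thm:upper}
Let $(a,b)\in\Reg(\kx,\ky,\kxy)$ and $\eps\in(0,1/2]$. Running TSM $\lceil\log_2(1/\eps)\rceil$ times, each time from the previous output, gives a point $z$ with
\begin{equation}\label{eq:goal}
\|z-z^\star\|_\mu^2\le\eps\|z^0-z^\star\|_\mu^2
\end{equation}
after $\bigO(a\log(1/\eps))$ $x$-calls and $\bigO(b\log(1/\eps))$ $y$-calls.
\end{theorem}

\subsection{Analysis of TSM}\label{sec:upper-analysis}

\paragraph{Proof of Proposition~\ref{prop:tsm}.}
Suppose first that $\theta\le\sqrt{\bar\kappa}$, so that $1\le\sigma\le\bar\kappa$. In the rescaled variables, \eqref{eq:constants} holds with $L_x=\kx/\sigma^2$, $L_y=\ky$ and $M=\bar\kappa/\sigma\ge1$. In line 3, assign the primal quadratic to $u$ and the dual quadratic to $\phi$. The constants remain valid and the operator is $\frac12$-strongly monotone. By Lemma~\ref{lem:cost}(ii), the $N\le7\sigma$ iterations cost
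\[
\bigO\big(\bar\kappa+\theta\sqrt{\kx}\big)\ \text{$x$-calls}\qquad\text{and}\qquad\bigO\big(\bar\kappa+(\bar\kappa/\theta)\sqrt{\ky}\big)\ \text{$y$-calls}.
\]
Exchanging the players gives the same expressions for $\theta>\sqrt{\bar\kappa}$. Points of $\Reg$ satisfy $a,b\ge\bar\kappa$ and $ab\ge\bar\kappa\sqrt{\kx\ky}$. So our choice of $\theta$ makes these counts $\bigO(a)$ and $\bigO(b)$.

Inequality~\eqref{eq:cycle} is symmetric in the players, so it suffices to analyze Algorithm~\ref{alg:tsm}. For $y\in\Y$ and $p=(p_x,p_y)$ with $p_x\in\X$, define
\[
\Psi_y(p):=\Lcal(p_x,y)+\tfrac12\|y-p_y\|^2,\qquad \Psi(p):=\sup_{y\in\Y}\Psi_y(p).
\]
The function $\Psi_y(p)$ is convex in $p$, and it is concave in $y$ because $\mu_y=1$. By line 4, $s_x^t$ is a subgradient of $\Lcal(\cdot,y^t)$ at $x^t$, and $s_y^t$ is a supergradient of $\Lcal(x^t,\cdot)$ at $y^t$. Since $p_y^t=y^t+s_y^t$, the point $y^t$ maximizes $y\mapsto\Psi_y(p^t)$, and $s^t\in\partial\Psi_{y^t}(p^t)$. Therefore
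\begin{equation}\label{eq:minorant}
\Psi(p)\ge\Psi_{y^t}(p)\ge\Psi(p^t)+\inner{s^t}{p-p^t}\qquad\text{for all }p.
\end{equation}
Next, $s^t+p^t-c^t=(e_x^t,-2e_y^t)$ and $p^t-c^t=\big(x^t-c_x^t,\ \frac12(y^t-c_y^t)-e_y^t\big)$. Since $\|e^t\|\le\frac1{32}\|z^t-c^t\|$,
\[
\|s^t+p^t-c^t\|\le\tfrac1{16}\|z^t-c^t\|\le\|p^t-c^t\|,
\qquad\text{that is,}\qquad
\inner{s^t}{p^t-c^t}\le-\tfrac12\|s^t\|^2 .
\]
Apply~\eqref{eq:minorant} at $p^{t-1}$ and at $p$, and use $\omega_t^2\le\Omega_t$. With the convention $\Omega_0\Psi(p^0)=0$,
\begin{align*}
\Omega_t\Psi(p^t)-\Omega_{t-1}\Psi(p^{t-1})-\omega_t\Psi_{y^t}(p)
&\le\Omega_t\inner{s^t}{p^t-c^t}+\omega_t\inner{s^t}{w^{t-1}-p}\\
&\le\tfrac12\|w^{t-1}-p\|^2-\tfrac12\|w^t-p\|^2 .
\end{align*}
Sum over $t$ with $p=(x,y^+)$. Concavity in $y$ gives $\sum_t\omega_t\Psi_{y^t}(p)\le\Omega_N\Lcal(x,y^+)$, and by definition $\Psi(p^N)\ge\Lcal(x^+,y)$. Hence
\[
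\Lcal(x^+,y)-\Lcal(x,y^+)\le\frac{2}{N^2}\big(\|x-x^0\|^2+\|y^+-y^0\|^2\big).
\]
Now~\eqref{eq:cycle} follows from $N\ge6\sigma$ and $\|\cdot\|\le\sigma\|\cdot\|_\mu$. \qed

\paragraph{Proof of Theorem~\ref{thm:upper}.}
At $z=z^\star$, the left side of~\eqref{eq:cycle} is at least $\frac12\|z^+-z^\star\|_\mu^2$. The right side is at most $\frac1{18}(3\|z^0-z^\star\|_\mu^2+2\|z^+-z^\star\|_\mu^2)$. So each run multiplies the squared distance to $z^\star$ by at most $3/7$. \qed

\section{Lower Bounds for Nonlinear Couplings}\label{sec:lower}

Throughout this section, fix $\kx,\ky\ge4$ and $\kxy>0$. A \emph{normalized instance} is a problem~\eqref{eq:problem} with $u=v=0$, $\mu_x=\mu_y=1$, $\phi\in\Scal(\kx,\ky,\kxy)$ and $\|z^\star\|\le1$.

\begin{definition}
A budget $(N_x,N_y)$ is \emph{$\eps$-sufficient} if in every dimension there is a randomized method that makes at most $N_x$ $x$-calls and $N_y$ $y$-calls and, on every normalized instance, returns $z$ with $\|z-z^\star\|^2\le\eps$ with probability at least $1/2$.
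\end{definition}

Any budget that guarantees~\eqref{eq:goal} is $\eps$-sufficient, as one sees by taking $z^0=0$.

\subsection{Chains for Two Oracles}

\begin{definition}\label{def:chain}
A differentiable function $\psi(x,y)$ is a \emph{chain}, with an initial set $R_0$ of coordinates and trigger sets $(I_j)_{j\notin R_0}$, if $j\in I_j$ and $\partial_j\psi(z)=0$ whenever $z$ vanishes on $I_j$.

A sequence of calls \emph{reveals} a set $R$ of coordinates as follows. Initially $R=R_0$. An $x$-call adds every coordinate $j$ of $x$ whose trigger set meets the current $R$. A $y$-call does the same for the coordinates of $y$.
\end{definition}

The next lemma reduces lower bounds for arbitrary methods to counting revealed coordinates. It is proved in Appendix~\ref{app:hiding}.

\begin{lemma}\label{lem:hiding}
Let $\psi\in\Scal(\kx/4,\ky/4,\kxy/2)$ be a chain. Let $\hat z$ have no zero coordinate, and let $\varrho$ be the norm of the gradient of $\psi(z)+\|x\|^2-\|y\|^2$ at $\hat z$. Suppose that every set $R$ revealed within the budget $(N_x,N_y)$ satisfies
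\[
\|\hat z_{R^c}\|-\varrho>\sqrt\eps\,\big(\|\hat z\|+\varrho\big).
\]
Then $(N_x,N_y)$ is not $\eps$-sufficient.
\end{lemma}

We always apply it in the following way. Given $T>0$, let $\rho\in(0,1)$ solve
\begin{equation}\label{eq:rho}
\rho^{-1/2}-\rho^{1/2}=1/T .
\end{equation}
Then $\rho\ge e^{-1/T}$, because $2\sinh(\tau/2)\ge\tau$ for $\tau\ge0$. The coordinates will be grouped into blocks $0,\dots,m$. Block $i$ of $\hat z$ will have norm a fixed multiple of $\rho^i$, and $\varrho$ will tend to zero as $m\to\infty$. Suppose that, for every $m$, the budget reveals nothing beyond block $k$. As $m\to\infty$, the ratio $(\|\hat z_{R^c}\|-\varrho)/(\|\hat z\|+\varrho)$ is at least $\rho^{k+1}-o(1)$. So an $\eps$-sufficient budget must have $\rho^{k+1}\le\sqrt\eps$, and therefore
\begin{equation}\label{eq:depth}
k+1\ge\frac T2\log\frac1\eps .
\end{equation}

\subsection{A Gated Coupling}\label{sec:gadget}

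The standard hard instance is the bilinear chain $\sum_iy_i(x_i-x_{i+1})$. We slow it down by replacing each scalar with a block of $n$ coordinates, tied together by a stiff quadratic path. To keep $M$ small, the coupling must act on block averages. However, the gradient of an average exposes its whole block at once. We therefore multiply each link by a gate, which is closed unless a later block is already nonzero.

The gate destroys convex-concavity. The stiff path restores convexity in all directions except that of the solution itself. Curvature in that direction is not affordable near the solution, since it would make the solution decay too quickly along the chain. We add it only where the \emph{other} player is far from the shape of the solution, and this turns out to be enough.

One link involves four consecutive blocks. Write $\xi=(\xi_0,\xi_1,\xi_2,\xi_3)\in(\R^n)^4$, with scalar entries $\xi^{(1)},\dots,\xi^{(4n)}$ and normalized block averages $\bar\xi_i:=\inner{\one}{\xi_i}/\sqrt n$. The same notation applies to $\eta\in(\R^{n'})^4$, with $n'$ in place of $n$.

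\begin{proposition}\label{prop:gadget}
There is a universal constant $C_0$ such that, for all $n,n'\ge1$ and $\rho\in(0,1)$, some function $\Theta(\xi,\eta)$ has the following properties.
\begin{enumerate}
\item[(i)] $\Theta\in\Scal(C_0n^2,C_0n'^2,C_0)$.
\item[(ii)] If $\xi$ and $\eta$ are positive multiples of $\one$, then $\nabla\Theta(\xi,\eta)$ equals the gradient of $\bar\eta_1(\bar\xi_1-\rho\bar\xi_2)$.
\item[(iii)] Let entry $j$ of $\xi$ lie in block $i$. If $\xi^{(l)}=0$ for all $l\ge j-1$ and $\eta_{i'}=0$ for all $i'>i$, then $\partial\Theta/\partial\xi^{(j)}=0$. The same holds with $\xi$ and $\eta$ exchanged.
\end{enumerate}
\end{proposition}

We assemble $\Theta$ from three pieces.

\paragraph{The path.} Define the linear maps
\[
s(\xi):=32n\big(\xi^{(j+1)}-\xi^{(j)}\big)_{j=1}^{4n-1},\qquad t(\xi):=2\sqrt n\,\xi^{(1)} .
\]
The open cone $\K:=\{\xi:\|s(\xi)\|<t(\xi)\}$ consists of positive, nearly constant vectors. With $\mathcal Q:=\{(s,t):\|s\|\le t\}$ the second-order cone, let
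\[
E(\xi):=\|s(\xi)\|^2+\dist^2\big((s(\xi),t(\xi)),\mathcal Q\big).
\]

\paragraph{The gate.} Fix a smooth $\chi:\R\to[0,1]$ that equals $0$ on $(-\infty,\frac1{100}]$ and $1$ on $[\frac1{50},\infty)$. Let $P(\xi):=\|\xi_3\|^2$ and $Q(\xi):=\|\xi_1\|^2+\|\xi_2\|^2+\|\xi_3\|^2$, and set
\[
G(\xi,\eta):=\chi\left(\frac{P(\xi)+P(\eta)}{Q(\xi)+Q(\eta)}\right)\bar\eta_1\big(\bar\xi_1-\rho\bar\xi_2\big).
\]

\paragraph{The compensator.} Fix a $C^2$ function $f$, supported in $[-1,1]$, that equals $\max\{1-\tau,0\}^3$ for $\tau\ge0$. Then $f''\ge0$ on $[0,\infty)$ and $f''\ge1$ on $[0,\frac12]$. Set
\[
r(\eta):=\sqrt{Q(\eta)}\left(1-\chi\Big(\frac{P(\eta)}{5Q(\eta)}\Big)\right),\qquad
\Gamma(\xi,\eta):=r(\eta)^2f\Big(\frac{\bar\xi_0}{r(\eta)}\Big).
\]
Thus $r=\sqrt Q$ when $P\le Q/20$, and $r=0$ when $P\ge Q/10$.

\medskip
Each of $G$, $r$ and $\Gamma$ is defined to be zero where a denominator vanishes. For universal constants $\gamma_1,\gamma_2$ chosen in Section~\ref{sec:lower-analysis}, we take
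\begin{equation}\label{eq:theta}
\Theta(\xi,\eta):=G(\xi,\eta)+\gamma_1\big[\Gamma(\xi,\eta)-\Gamma(\eta,\xi)\big]+\gamma_2\big[E(\xi)-E(\eta)\big].
\end{equation}

\subsection{The Lower Bound}

\begin{theorem}\label{thm:lower}
Let $\kx,\ky\ge4$, $\kxy>0$ and $0<\eps\le e^{-13}$, and put $\ell=\log(1/\eps)$. Every $\eps$-sufficient budget satisfies
\[
N_x\gtrsim(\sqrt{\kx}+\kxy)\,\ell,\qquad N_y\gtrsim(\sqrt{\ky}+\kxy)\,\ell,\qquad N_xN_y\gtrsim\kxy\sqrt{\kx\ky}\,\ell^2 .
\]
\end{theorem}

Taking $N_x=N_y$ here and $a=b$ in Theorem~\ref{thm:upper} settles the usual oracle model.

\begin{corollary}
Under the same assumptions, the number of evaluations of $\nabla\phi$ needed to guarantee~\eqref{eq:goal} is of the order~\eqref{eq:truth}, for deterministic and randomized methods alike.
\end{corollary}

\subsection{Analysis of the Gated Coupling and Proof of the Lower Bound}\label{sec:lower-analysis}

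We begin with two lemmas on the pieces of $\Theta$.

\begin{lemma}\label{lem:path}
\begin{enumerate}
\item[(i)] Every $d\in(\R^n)^4$ satisfies $\|d\|^2\le5\big(\bar d_0^{\,2}+\|s(d)\|^2\big)$.
\item[(ii)] Every $\xi\in\K$ satisfies $P(\xi)>Q(\xi)/7$ and $0<\bar\xi_0\le\sqrt{Q(\xi)}$.
\item[(iii)] $E$ is convex with $\bigO(n^2)$-Lipschitz gradient, and it is $C^2$ where $\|s(\xi)\|\ne|t(\xi)|$. At such points, $\nabla^2E[d,d]=2\|s(d)\|^2$ if $\xi\in\K$, and $\nabla^2E\succeq\frac14I$ otherwise.
\end{enumerate}
\end{lemma}
\begin{proof}
By Cauchy--Schwarz, each entry of $d$ differs from $d^{(1)}$ by at most $\sqrt{4n}\,\|s(d)\|/(32n)$. Hence
\begin{equation}\label{eq:poincare}
\|d-d^{(1)}\one\|\le\|s(d)\|/8 .
\end{equation}
This gives $\|d\|\le|t(d)|+\|s(d)\|/8$ and $|\bar d_0-t(d)/2|\le\|s(d)\|/8$. So $\|d\|\le2|\bar d_0|+\frac38\|s(d)\|$, which implies (i).

For $\xi\in\K$, \eqref{eq:poincare} places every $\|\xi_i\|$ and every $\bar\xi_i$ in $[\frac38t(\xi),\frac58t(\xi)]$. Thus $P/Q\ge9/59>1/7$ and $\bar\xi_0^2\le\frac{25}{64}t(\xi)^2\le Q(\xi)$. This is (ii).

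For (iii), the squared distance to a closed convex set is convex with $2$-Lipschitz gradient, and the map $\xi\mapsto(s,t)$ has norm at most $66n$. The squared distance to $\mathcal Q$ equals $0$ if $t>\|s\|$, equals $\frac12(\|s\|-t)^2$ if $|t|<\|s\|$, and equals $\|s\|^2+t^2$ if $t<-\|s\|$. In the middle case, with $\hat s=s(\xi)/\|s(\xi)\|$,
\[
\nabla^2E[d,d]\ge2\|s(d)\|^2+\big(\inner{\hat s}{s(d)}-t(d)\big)^2\ge\tfrac12\big(\|s(d)\|^2+t(d)^2\big)\ge\tfrac14\|d\|^2 .
\]
The second inequality uses $(\alpha-\beta)^2\ge\beta^2/2-\alpha^2$. The other two cases are immediate.
\end{proof}

\begin{lemma}\label{lem:bounded}
The functions $G$ and $\Gamma$ are $C^1$. They are $C^2$ where $\bar\xi_0Q(\eta)\ne0$, and there $\|\nabla^2G\|\le C_2$ and $\|\nabla^2\Gamma\|\le C_2$ for a universal constant $C_2$.
\end{lemma}
\begin{proof}
Let $q=Q(\xi)+Q(\eta)$. The numerator and denominator inside the gate are at most $q$, with gradients of norm at most $2\sqrt q$ and Hessians of norm at most $2$. So for $q>0$, the gate factor has gradient $\bigO(q^{-1/2})$ and Hessian $\bigO(q^{-1})$. The bilinear factor, its gradient and its Hessian are $\bigO(q)$, $\bigO(\sqrt q)$ and $\bigO(1)$. By the product rule, $G$ obeys these same three bounds. In particular, it is $C^1$ with zero gradient where $q=0$.

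The same calculation shows that $r$ has gradient $\bigO(1)$ and Hessian $\bigO(Q^{-1/2})$ where $Q>0$. Let $F(w,r)=r^2f(w/r)$ for $r>0$, and $F(w,0)=0$. Since $f$ has compact support, $F$ is $\bigO(r^2)$, its first derivatives are $\bigO(r)$, and its second derivatives are $\bigO(1)$. As $F$ vanishes for $r\le|w|$, it is $C^2$ up to $r=0$ when $w\ne0$. The claims for $\Gamma=F(\bar\xi_0,r(\eta))$ follow from the chain rule and $r\le\sqrt Q$.
\end{proof}

\paragraph{Proof of Proposition~\ref{prop:gadget}.}
Take $\gamma_1=5C_2$ and $\gamma_2=4C_2(1+2\gamma_1)$.

\emph{Property (i).} By Lemmas~\ref{lem:path} and~\ref{lem:bounded}, $\Theta$ is $C^1$, and it is $C^2$ outside the zero set of a nonzero polynomial. There its diagonal Hessian blocks are $\bigO(n^2)$ and $\bigO(n'^2)$. The mixed block is $\bigO(1)$, because $E(\xi)$ and $E(\eta)$ do not contribute to it. By (H1) and (H3), it remains to check the signs of the diagonal blocks at these points. We show $\nabla^2_{\xi\xi}\Theta\succeq0$ in three cases.

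\smallskip
\noindent\textbf{Case 1:} $\xi\notin\K$. Then $\nabla^2_{\xi\xi}\Theta\succeq\big(\gamma_2/4-C_2(1+2\gamma_1)\big)I=0$.

\smallskip
In the remaining cases $\xi\in\K$. By Lemma~\ref{lem:path}(ii), $r$ vanishes on $\K$, so $\Gamma(\eta,\cdot)$ vanishes near $\xi$. Also $\bar\xi_0>0$, so $\Gamma(\cdot,\eta)$ is convex near $\xi$.

\smallskip
\noindent\textbf{Case 2:} $\xi\in\K$ and $P(\xi)+P(\eta)>\frac1{50}(Q(\xi)+Q(\eta))$. The gate equals one nearby, so $G$ is locally linear in $\xi$. All other terms of~\eqref{eq:theta} are locally convex in $\xi$.

\smallskip
\noindent\textbf{Case 3:} $\xi\in\K$ and $P(\xi)+P(\eta)\le\frac1{50}(Q(\xi)+Q(\eta))$. Since $P(\xi)>Q(\xi)/7$, we get $Q(\xi)\le\frac7{43}Q(\eta)$, and then $P(\eta)\le Q(\eta)/43$. Hence $r(\eta)=\sqrt{Q(\eta)}$, and Lemma~\ref{lem:path}(ii) gives $0<\bar\xi_0/r(\eta)\le\sqrt{7/43}<\frac12$. Therefore
\[
\nabla^2_{\xi\xi}\Gamma(\xi,\eta)[d,d]=f''\big(\bar\xi_0/r(\eta)\big)\,\bar d_0^{\,2}\ge\bar d_0^{\,2}.
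\]
By Lemma~\ref{lem:path}(i) and (iii), and since $2\gamma_2\ge\gamma_1=5C_2$,
\[
\nabla^2_{\xi\xi}\Theta[d,d]\ge-C_2\|d\|^2+\gamma_1\bar d_0^{\,2}+2\gamma_2\|s(d)\|^2\ge0 .
\]

This argument used only that $G$ has Hessian bounded by $C_2$ and is bilinear where the gate is open. It therefore applies to $-\Theta$ with $\xi$ and $\eta$ exchanged, and gives $\nabla^2_{\eta\eta}\Theta\preceq0$.

\emph{Property (ii).} When $\xi$ and $\eta$ both lie in their cones, the gate is open and both compensators vanish. There
\[
\Theta(\xi,\eta)=\bar\eta_1(\bar\xi_1-\rho\bar\xi_2)+\gamma_2\big(\|s(\xi)\|^2-\|s(\eta)\|^2\big).
\]
Positive multiples of $\one$ lie in the cones and have $s=0$.

\emph{Property (iii).} We check each term that depends on $\xi$.
\begin{itemize}
\item If $j=1$, then $\xi=0$ and $\nabla E(\xi)=0$. Let $j>1$. The gradient of $E$ with respect to $s$ is a multiple of $s$. The entry $\xi^{(j)}$ enters only through its differences with its neighbors, and these vanish.
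\item If $i\le2$, then $P(\xi)=P(\eta)=0$, and so $\nabla G=0$. If $i=3$, then $G$ is an even function of $\xi^{(j)}$, which is zero.
\item $\Gamma(\eta,\xi)$ is an even function of $\xi^{(j)}$.
\item $\Gamma(\xi,\eta)$ depends on $\xi$ only through block $0$. If $i=0$, then $Q(\eta)=0$ and $\Gamma(\cdot,\eta)\equiv0$.
\end{itemize}
The argument for $\eta$ is the same. \qed

\paragraph{Proof of Theorem~\ref{thm:lower}.}
Let $(N_x,N_y)$ be $\eps$-sufficient, and note that $\ell\ge13$. We apply~\eqref{eq:depth} to three chains, of which the first two are classical~\cite{Nesterov,ZHZ}. In each case $\rho$ is given by~\eqref{eq:rho}. The \emph{residual} is the gradient of $\psi+\|x\|^2-\|y\|^2$ at $\hat z$. We always add to $\psi$ a linear function, supported on $R_0$, that cancels the residual on $R_0$. This affects neither the constants nor the chain property.

\medskip
\noindent\textbf{Step 1: one block alone.} Let $T=\sqrt{\kx/32}$ and
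\[
\psi=T^2\sum_{i=0}^{m-1}(x_i-x_{i+1})^2,\qquad \hat x_i=\rho^i,
\]
with scalar blocks and no $y$-coordinates. This function is $8T^2=\kx/4$-smooth. It is a chain with $R_0=\{x_0\}$, where each coordinate is triggered by its predecessor and everything after the predecessor. Since $T^2(\rho^{-1}-2+\rho)=1$, the residual vanishes except at $x_m$, where it tends to zero. The budget reveals nothing beyond block $N_x$, so $N_x+1\ge T\ell/2$. As $T\ell\ge4$, we get $N_x\ge T\ell/4\gtrsim\sqrt{\kx}\,\ell$. By symmetry, $N_y\gtrsim\sqrt{\ky}\,\ell$. In particular, $N_x,N_y\ge1$.

\medskip
\noindent\textbf{Step 2: the interaction alone.} Let $T=\kxy/8$ and
\begin{equation}\label{eq:bilinear}
\psi=2T\sum_{i=0}^{m-1}y_i(x_i-x_{i+1}),\qquad \hat x_i=\rho^i,\quad \hat y_i=\rho^{i+1/2}.
\end{equation}
Its interaction constant is at most $4T=\kxy/2$. It is a chain as in Step 1, for the order $x_0,y_0,x_1,y_1,\dots$. By~\eqref{eq:rho},
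\begin{equation}\label{eq:stationary}
T(\hat x_i-\hat x_{i+1})=\hat y_i,\qquad T(\hat y_{i-1}-\hat y_i)=\hat x_i ,
\end{equation}
so the residual again vanishes outside block $m$ and tends to zero. Reaching block $k$ takes $k$ calls of each type. Hence $\min\{N_x,N_y\}+1\ge\kxy\ell/16$, and so
\begin{equation}\label{eq:both}
\min\{N_x,N_y\}\ge\kxy\ell/32 .
\end{equation}

\medskip
\noindent\textbf{Step 3: the product.} Put $C_1=4e^4C_0$ and $T=\kxy/(4C_1)$. If $T<1$, the product bound follows from Step 1. So assume $T\ge1$, which gives $\rho\ge1/e$. Choose the block lengths
\[
n=\left\lceil\frac{8N_x}{T\ell}\right\rceil,\qquad n'=\left\lceil\frac{8N_y}{T\ell}\right\rceil .
\]
By~\eqref{eq:both}, $nn'\lesssim N_xN_y/(\kxy\ell)^2$. It therefore suffices to prove $2\kxy nn'>\sqrt{\kx\ky}$. Suppose instead that
\begin{equation}\label{eq:contra}
2\kxy nn'\le\sqrt{\kx\ky}.
\end{equation}

Let $x_0,\dots,x_m\in\R^n$ and $y_0,\dots,y_m\in\R^{n'}$. Define the windows
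\[
\xi^i:=(\rho x_{i-1},\ x_i,\ \rho^{-1}x_{i+1},\ \rho^{-2}x_{i+2}),\qquad
\eta^i:=(\rho y_{i-1},\ y_i,\ \rho^{-1}y_{i+1},\ \rho^{-2}y_{i+2}),
\]
and let
\[
\psi(x,y):=\sum_{i=1}^{m-2}\Theta(\alpha\xi^i,\beta\eta^i),\qquad
\alpha:=\frac1n\sqrt{\frac{\kx}{4C_1}},\qquad\beta:=\frac{2T}{\alpha}.
\]

\emph{Constants.} Each block lies in at most four windows, so the maps $x\mapsto(\xi^i)_i$ and $y\mapsto(\eta^i)_i$ have squared norm at most $4e^4$. Proposition~\ref{prop:gadget}(i) gives $\psi\in\Scal(C_1\alpha^2n^2,C_1\beta^2n'^2,C_1\alpha\beta)$. The first constant is $\kx/4$ and the third is $\kxy/2$. The second equals $(\kxy nn')^2/\kx$, which is at most $\ky/4$ by~\eqref{eq:contra}.

\emph{Residual.} Let $\hat x_i=\rho^i\one/\sqrt n$ and $\hat y_i=\rho^{i+1/2}\one/\sqrt{n'}$. Every window of $\hat z$ is a positive multiple of $\one$. By Proposition~\ref{prop:gadget}(ii), $\nabla\psi(\hat z)$ is the gradient of $2T\sum_{i=1}^{m-2}\bar y_i(\bar x_i-\bar x_{i+1})$. The block averages of $\hat z$ are the numbers in~\eqref{eq:bilinear}, so~\eqref{eq:stationary} makes the residual vanish on blocks $2,\dots,m-2$. We let $R_0$ consist of blocks $0$ and $1$. The remaining residual lies on blocks $m-1$ and $m$, and it tends to zero.

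\emph{Revealed coordinates.} By Proposition~\ref{prop:gadget}(iii), $\psi$ is a chain. The trigger set of the $j$th coordinate of $x$, lying in block $k$, consists of the coordinates of $x$ from the $(j-1)$st onward and the blocks of $y$ after block $k$. The trigger sets for $y$ are symmetric. The revealed coordinates of $x$ and of $y$ therefore always form prefixes.

Let $k$ be the last block in which some coordinate of $x$ or $y$ is revealed. In blocks $k$ and later, a call reveals at most one new coordinate, namely the next one of its own variable. When $k\ge2$ is first reached, just one coordinate of block $k$ is revealed. So reaching block $k+1$ takes at least $n$ further $x$-calls or at least $n'$ further $y$-calls. Within the budget,
\[
k+1\le3+\frac{N_x}n+\frac{N_y}{n'}\le3+\frac{T\ell}4<\frac{T\ell}2 .
\]
This contradicts~\eqref{eq:depth}. Hence~\eqref{eq:contra} fails, and $N_xN_y\gtrsim\kxy\sqrt{\kx\ky}\,\ell^2$. \qed

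\section{Problems without Strong Convexity}\label{sec:cc}

Now let $\phi$ be only convex-concave, and let $\X$ and $\Y$ have diameters at most $D_x$ and $D_y$. A point $z\in\X\times\Y$ is \emph{$\eps$-optimal} if its duality gap $\sup_{y'\in\Y}\Lcal(x,y')-\inf_{x'\in\X}\Lcal(x',y)$ is at most $\eps$. The role of the condition numbers is taken by
\[
K_x:=1+\frac{L_xD_x^2}\eps,\qquad K_y:=1+\frac{L_yD_y^2}\eps,\qquad K_{xy}:=\frac{MD_xD_y}\eps .
\]

\subsection{Guarantees for Convex-Concave Problems}

\begin{theorem}\label{thm:cc}
There are universal constants $C$ and $K_0$ for which the following hold.
\begin{enumerate}
\item[(i)] For every $(a,b)\in\Reg(K_x,K_y,K_{xy})$, a deterministic method finds an $\eps$-optimal point with at most $Ca$ $x$-calls and $Cb$ $y$-calls.
\item[(ii)] Let $K_x,K_y\ge K_0$ and $M>0$, and let $u,v$ be the indicators of Euclidean balls of diameters $D_x,D_y$. Suppose that in every dimension some randomized method with budget $(N_x,N_y)$ finds an $\eps$-optimal point with probability at least $1/2$ for every $\phi\in\Scal(L_x,L_y,M)$. Then $(CN_x,CN_y)\in\Reg(K_x,K_y,K_{xy})$.
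\end{enumerate}
\end{theorem}
\begin{proof}
(i) Add $\frac{\mu_x}2\|x-x^0\|^2-\frac{\mu_y}2\|y-y^0\|^2$ to $\phi$, with $\mu_x=\eps/(2D_x^2)$ and $\mu_y=\eps/(2D_y^2)$. The resulting condition numbers are at most $2K_x$, $2K_y$ and $2K_{xy}$, so Proposition~\ref{prop:tsm} applies to $(2a,2b)$. Each squared norm in~\eqref{eq:cycle} is at most $\eps$, so one run of TSM gives a regularized gap of at most $\eps/9$. The original gap is larger by at most $\eps/2$.

(ii) Center the balls at the origin. Let $\eps_0=e^{-13}$ and $\Delta=2\eps/\eps_0$, and set
\[
\kx=\frac{L_xD_x^2}{4\Delta},\qquad\ky=\frac{L_yD_y^2}{4\Delta},\qquad\kxy=\frac{MD_xD_y}{4\Delta}.
\]
For $K_0$ large enough, $\kx,\ky\ge4$, and the three numbers are within universal factors of $K_x,K_y,K_{xy}$. Given a normalized instance $\phi$, the function $\Delta\,\phi(2x/D_x,2y/D_y)$ lies in $\Scal(L_x,L_y,M)$ and has its saddle point in $\X\times\Y$. In the normalized variables, its duality gap at $z$ is at least $\frac\Delta2\|z-z^\star\|^2$. So $(N_x,N_y)$ is $\eps_0$-sufficient, and Theorem~\ref{thm:lower} applies.
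\end{proof}

Taking equal budgets gives the second row of Table~\ref{tab:rates}. For bilinear couplings, $L_x$ and $L_y$ affect only terms of order $1/\sqrt\eps$. For general couplings they enter the leading term, of order $1/\eps$.

\subsection{Application to Compositions}

Consider again $\phi(x,y)=g_0(x)+\inner y{g(x)}$ and $v=h^*$. Suppose that each $g_j$ is convex and $L_j$-smooth, and that $\X$ and the multiplier set $\Y=\operatorname{dom}h^*\subseteq\R^m_+$ are compact. Then~\eqref{eq:constants} holds with
\[
L_x=L_0+\max_{y\in\Y}\sum_{j=1}^my_jL_j,\qquad M=\max_{x\in\X}\|\nabla g(x)\|,\qquad L_y=0 .
\]
Here $K_y=1$, so the product condition in~\eqref{eq:region} follows from the other two. Theorem~\ref{thm:cc}(i) gives the additive bound
\[
\bigO\left(1+\sqrt{\frac{L_xD_x^2}\eps}+\frac{MD_xD_y}\eps\right),
\]
using only values of $g$ and weighted sums of component gradients. This has the same form as the number of proximal steps in~\cite{ZL,ZG}. Those methods localize the multipliers, and they need only $\bigO(1/\sqrt\eps)$ calls to a stronger oracle that returns the entire Jacobian. Our results explain why an additive bound is available for compositions: linearity in the multiplier keeps the ratio~\eqref{eq:price} bounded. When both blocks are curved and that ratio is large, no method based on partial gradients can separate the costs.

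\begin{remark}\label{rem:holder}
Additivity also fails for the H\"older smooth classes considered in~\cite{ZG,NG}. Take $D_x=D_y=1$ and $L_x=L_y=L$. On $\X\times\Y$, our hard instances have $(L,p)$-H\"older continuous partial gradients in their own variables, for every $p\in[0,1]$. An additive rate would be $\bigO\big((L/\eps)^{2/(1+3p)}+M/\eps\big)$. Choose $M$ so that both terms equal the same number $N$. Theorem~\ref{thm:cc}(ii) then requires $\Omega(N^{3(1+p)/4})$ gradients, which is polynomially larger than $N$ for every $p>1/3$. We do not know the exact complexity for $p<1$.
\end{remark}

\appendix
\section{Deferred Proof of Lemma~\ref{lem:hiding}}\label{app:hiding}

A random rotation makes the unrevealed coordinates of a query small, but not zero. We first modify the chain so that it ignores small coordinates, and then remove the effect of very large queries. Both modifications use cutoffs that vary on a logarithmic scale, and they change the Hessian bounds arbitrarily little. The final step follows the rotation argument of~\cite{WS,CDHS}.

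Replacing $\psi$ by $\psi(c\,\cdot)/c^2$ and $\hat z$ by $\hat z/c$, we may assume $\|\hat z\|+\varrho=1$. Let $d$ be the number of coordinates of $\psi$, and let $\Hcal=\Hcal(\kx/4,\ky/4,\kxy/2)$. This set is closed under multiplication by scalars in $[0,1]$, and under $H\mapsto ZHZ$ for diagonal $0\preceq Z\preceq I$.

Call a smooth function $\zeta:[0,\infty)\to[0,1]$ a \emph{$\delta$-slow cutoff} if it is $0$ near zero, is $1$ for large arguments, and satisfies $|w\zeta'(w)|\le\delta$ and $|w^2\zeta''(w)|\le\delta$. One exists for every $\delta\in(0,1)$: compose a smooth step with a small multiple of $\log w$. Rescaling the argument preserves these properties, so the transition can be placed below or above any given positive number.

\paragraph{Step 1: ignoring small coordinates.}
Take a $\delta$-slow cutoff $\zeta$ that is $1$ on $[\min_j\hat z_j^2/16,\infty)$ and $0$ on some interval $[0,w_0]$ with $w_0>0$. Let $\tau=\sqrt{w_0/d}$. For $j\notin R_0$, define
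\[
w_j(z):=\sum_{l\in I_j}\max\{|z_l|-\tau,0\}^2,\qquad \pi_j(z):=\zeta(w_j(z))\,z_j .
\]
For $j\in R_0$, let $\pi_j(z):=z_j$. Put $\tilde\psi:=\psi\circ\pi$. Since $j\in I_j$ and $\tau\le|\hat z_j|/4$, we have $\tilde\psi=\psi$ near $\hat z$. Moreover,
\begin{equation}\label{eq:robust}
|z_l|\le\tau\ \text{ for all }l\in I_j\quad\Longrightarrow\quad\partial_j\tilde\psi(z)=0,
\end{equation}
because then $\zeta(w_j)=0$ and $\partial_jw_l=0$ for every $l$.

The map $\pi_j$ vanishes where $w_j\le w_0$. Where $w_j\ge w_0$, we have $\|z_{I_j}\|\le2\sqrt{w_j}$ and $\|\nabla w_j\|=2\sqrt{w_j}$, and $\|\nabla^2w_j\|\le2$ almost everywhere. Let $\mathbf e_j$ be the $j$th basis vector, and let $L$ be a Lipschitz constant of $\nabla\psi$. On this set,
\[
\|\nabla\pi_j-\zeta(w_j)\mathbf e_j\|\le4\delta,\qquad
\|\nabla^2\pi_j\|\le\frac{16\delta}{\sqrt{w_j}},\qquad
|\partial_j\psi(\pi(z))|\le L\|z_{I_j}\|\le2L\sqrt{w_j}.
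\]
The last bound comes from the chain property, by comparing $\pi(z)$ with the point obtained by setting its coordinates in $I_j$ to zero.

If $\psi$ were $C^2$, the chain rule would give, almost everywhere,
\[
\nabla^2\tilde\psi=(\nabla\pi)^\top\nabla^2\psi(\pi)\,\nabla\pi+\sum_j\partial_j\psi(\pi)\,\nabla^2\pi_j .
\]
By the three bounds above, this matrix lies within $C_\psi\delta$ of $\Hcal$, where $C_\psi$ depends only on $d$ and $L$. In general, apply the same formula to mollifications of $\psi$. Their Hessians lie in $\Hcal$, their gradients converge uniformly to $\nabla\psi$, and each $\nabla^2\pi_j$ is bounded. By (H2) and (H3), $\tilde\psi$ has Hessians within $C_\psi\delta$ of $\Hcal$. Fix $\delta$ so that $C_\psi\delta\le\delta_0/2$, where $\delta_0:=\min\{1,\kxy/2\}$.

\paragraph{Step 2: embedding.}
Let $U$ and $V$ be matrices with $D$ rows and orthonormal columns, one column for each coordinate of $x$ and of $y$ respectively. Write $W=\operatorname{diag}(U,V)$. Take a $\delta'$-slow cutoff $\zeta_\infty$ that is $0$ on $[0,2]$ and $1$ on some interval $[r_\infty^2,\infty)$. On $\R^D\times\R^D$, define
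\[
\phi_W(z):=\big(1-\zeta_\infty(\|z\|^2)\big)\,\tilde\psi(W^\top z)+\|x\|^2-\|y\|^2 .
\]
The function $\tilde\psi$ grows at most quadratically and its gradient at most linearly. So the terms of $\nabla^2\phi_W$ that contain derivatives of $\zeta_\infty$ have norm at most a constant times $\delta'$, and the constant does not depend on $D$ or $W$. Fix $\delta'$ so that they have norm at most $\delta_0/2$. Then, almost everywhere,
\[
I\preceq\nabla^2_{xx}\phi_W\preceq(\kx/4+3)I\preceq\kx I,\qquad
I\preceq-\nabla^2_{yy}\phi_W\preceq\ky I,\qquad
\|\nabla^2_{xy}\phi_W\|\le\kxy .
\]
Also $\|\nabla\phi_W(W\hat z)\|=\varrho$, so strong monotonicity gives $\|z^\star-W\hat z\|\le\varrho$. In particular $\|z^\star\|\le1$, and $\phi_W$ is a normalized instance.

\paragraph{Step 3: random rotation.}
Draw $U$ and $V$ independently and uniformly. Fix a method with budget $(N_x,N_y)$ and fix its random bits. We run it against a \emph{truncated} oracle. At each call, this oracle first updates the revealed set $R$ as in Definition~\ref{def:chain}. It then gives the true answer, except that it deletes the terms $(1-\zeta_\infty)\,\partial_j\tilde\psi\cdot W\mathbf e_j$ with $j\notin R$ from the partial gradient. Its answer at $z$ is a function of $z$, $W^\top z$ and the revealed columns of $W$. We treat the output as one more query, so there are at most $N:=N_x+N_y+1$ queries $z^k=(x^k,y^k)$.

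For $D>d+N$, choose unit vectors $b_1,b_2,\dots$ measurably as follows. The vector $b_k$ is orthogonal to $b_1,\dots,b_{k-1}$ and to the columns of $U$ revealed before query $k$, and $x^k$ lies in the span of these vectors together with $b_k$. Condition on $V$, on those columns, and on $b_i$ and $U^\top b_i$ for $i<k$. These data determine the run up to query $k$, and hence $b_k$. They are unchanged if $U$ is multiplied by a rotation that fixes the revealed columns and $b_1,\dots,b_{k-1}$. The conditional law of $U$ is therefore invariant under such rotations, which gives
\[
\mathbb E\|U^\top b_k\|^2\le\frac{d}{D-d-N}.
\]
Fix $\vartheta\in(0,\frac12)$. By Markov's inequality, for large $D$ the event that $\sum_k\|U^\top b_k\|^2\le\vartheta^2$ and that the analogous bound holds for $V$ has probability at least $3/4$. Assume this event.

Write $x^k=x'+x''$, with $x'$ in the span of the revealed columns and $x''$ in the span of $b_1,\dots,b_k$. Then $\|U^\top x''\|\le\vartheta\|x''\|$ and $\|x^k\|\ge\|(I-UU^\top)x''\|\ge\|x''\|/2$. The unrevealed columns are orthogonal to $x'$. Arguing likewise for $y^k$, we obtain
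\begin{equation}\label{eq:small}
\|(W^\top z^k)_{R^c}\|\le2\vartheta\|z^k\|,
\end{equation}
where $R$ is the set revealed before query $k$.

Take $\vartheta\le\tau/(2r_\infty)$. If $\|z^k\|\le r_\infty$, then~\eqref{eq:small} and~\eqref{eq:robust} show that all deleted terms are zero, since their trigger sets do not meet $R$. If $\|z^k\|>r_\infty$, they are zero because $\zeta_\infty=1$. So the truncated run coincides with the true run.

Finally, let $z$ be the output and $R$ the final revealed set. If $\|z\|>2$, then $\|z-z^\star\|>1$. Otherwise, \eqref{eq:small} gives
\[
\|z-z^\star\|\ge\|z-W\hat z\|-\varrho\ge\|\hat z_{R^c}\|-4\vartheta-\varrho .
\]
There are finitely many sets $R$, so by hypothesis both lower bounds exceed $\sqrt\eps$ once $\vartheta$ is small enough. The choices of $\vartheta$ and $D$ do not depend on the method. Averaging over its random bits, we find a single $W$ for which it fails on $\phi_W$ with probability at least $3/4$. \qed

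\end{document}
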